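\documentclass[leqno,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\st}{\mathbb{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\vl}{v^{\mathrm{lin}}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}

\begin{document}
\title{Vacuum formation from smooth data for the compressible\\ Navier--Stokes equations in a polygon}
\author{Claude}
\date{Autonomous unpublished manuscript}
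\maketitle

\begin{abstract}
We prove that a viscous, heat-conducting ideal gas with constant coefficients and no-slip walls can form vacuum from smooth, strictly positive data. The domain is a polygon with a re-entrant corner. No force is needed, and the data may be arbitrarily close to equilibrium. The problem has exactly one bounded weak solution for a short time. Its density is continuous at each positive time and vanishes precisely on a segment that grows from the corner into the fluid.
\end{abstract}

\section{Introduction}
The purpose of this paper is to show that the set of states with positive density and positive internal energy is not invariant for the compressible Navier--Stokes equations in polygonal domains. We consider an ideal gas with constant viscosities and conductivity, enclosed by insulated no-slip walls. The gas is initially at rest and has a smooth positive density. We prove that it immediately tears along a segment issuing from a re-entrant corner, and we compute the length of this segment to leading order. To our knowledge, this is the first proof of vacuum formation from smooth positive data for this model.

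Much effort has gone into schemes that keep the density and the internal energy positive. Guermond, Maier, Popov and Tomas \cite{GMPT} achieve this with second-order accuracy under a hyperbolic time step restriction; see also \cite{Zhang,EG}. They work in an arbitrary polyhedral domain, with the above boundary conditions. They expect reasonable solutions to remain admissible, and they assume that vacuum does not form, because continuous dependence on the data can fail in its presence \cite{HoffSerre}. This assumption is true in one space dimension \cite{KS,HoffSmoller}. It is also true near equilibrium in smooth domains \cite{MN,VZ} and in the whole space \cite{Hoff}. The weak solution theories \cite{Lions,Feireisl} allow vacuum without deciding whether it appears, and this is a long-standing question in several dimensions; see Novotn\'y and Pokorn\'y \cite{NP}.

The known singular solutions do not answer this question. In the implosions of \cite{MRRS,GuHuang} the density tends to infinity. The cavitating profiles of \cite{GI,DoKhai} start from singular data. The boundary vacuum of \cite{HuangLi} concerns a different viscosity law. The loss of Lipschitz regularity at a no-slip wall in \cite{Illposed} comes from rough initial densities. The closest work is that of Kweon and Kellogg \cite{KK,Kweon,KweonSurvey} on viscous compressible flows in polygons. They split off the corner singularity of the velocity and observe that singularities travel along the streamline leaving a corner. As far as we know, they do not show that the density vanishes.

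The key observation is that the symmetric corner singularity $S$ of the viscous operator has positive divergence in the whole sector, and $\Div S$ is unbounded at the vertex. If $S$ enters the velocity with a positive coefficient, then it empties the corner without compressing the gas anywhere nearby. Two difficulties must be overcome. First, smooth data contain no singular part, so the coefficient is created by the initial viscous layer. We find its sign by means of a Rellich-type identity. Second, the velocity is not Lipschitz, yet we need a bound on the gradient of the density. We obtain one by measuring the gradient in a norm adapted to $S$. Following \cite{GMPT}, we treat transport and diffusion separately, and we use the velocity and the internal energy as unknowns in the diffusive part.

The paper is laid out as follows. The model and the assumptions are given in \S\ref{s:model}. The corner singularity and the initial layer are studied in \S\ref{s:corner}. The hyperbolic step and the parabolic step of the construction occupy \S\ref{s:hyp} and \S\ref{s:par}; their key results are Theorems~\ref{t:density} and~\ref{t:par}. The steps are combined in \S\ref{s:complete}, which contains the main result, Theorem~\ref{t:main}. Examples and consequences are given in \S\ref{s:illus}, and open questions in \S\ref{s:concl}.

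\section{The compressible Navier--Stokes equations}\label{s:model}
In this section we fix the setting and the notion of solution.

\subsection{Notation}
We use polar coordinates $(r,\varphi)$ in $\R^2$ and set $\bi:=(1,0)$. The \emph{axis} is the half-line $\{\varphi=0\}$. Fix $\beta\in(\frac\pi2,\pi)$ and let $K:=\{r>0,\ |\varphi|<\beta\}$. Let $\mathcal P$ be a bounded open convex polygon that contains the origin and is invariant under $x_2\mapsto-x_2$. The fluid occupies
\[
\Omega:=K\cap\mathcal P .
\]
The origin is a re-entrant corner of opening $2\beta$, and all other corners are convex. The upper halves $K_+$ of $K$ and $\Omega_+$ of $\Omega$ are convex. We write $\Omega_T:=(0,T)\times\Omega$, and $\|\cdot\|_s$ is the norm of $L^s(\Omega)$. A scalar is \emph{symmetric} if it is even in $x_2$. A vector field is symmetric if its first component is even and its second is odd. Our convention for gradients is $(\nabla v)_{ij}=\partial_jv_i$.

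\subsection{Model description}
The unknowns are the density $\rho$, the velocity $v$ and the specific internal energy $e$. With $E:=\rho e+\frac12\rho|v|^2$, they solve
\begin{subequations}\label{NS}
\begin{align}
&\partial_t\rho+\Div(\rho v)=0,\label{mass}\\
&\partial_t(\rho v)+\Div(\rho v\otimes v-\st(v))+\nabla p=f,\label{mom}\\
&\partial_tE+\Div((E+p)v-\st(v)v-k\nabla e)=f\cdot v,\label{ener}\\
&v|_{\partial\Omega}=0,\qquad \partial_ne|_{\partial\Omega}=0,\qquad (\rho,\rho v,E)|_{t=0}=(\rho_0,0,\rho_0e_0).
\end{align}
\end{subequations}
Here $p:=(\gamma-1)\rho e$ and $\st(v):=\mu(\nabla v+\nabla v^{\mathsf T})+(\lambda-\frac23\mu)(\Div v)I$. The numbers $\gamma>1$, $k>0$, the shear viscosity $\mu>0$ and the bulk viscosity $\lambda$ are constant. We set
\[
\nu:=\tfrac43\mu+\lambda,\qquad \vartheta:=\frac{\nu-\mu}{\nu+\mu},\qquad
Lv:=\Div\st(v)=\mu\Delta v+(\nu-\mu)\nabla\Div v .
\]

\begin{assumption}[Coefficients and data]\label{a:data}
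We assume the following.
\begin{enumerate}
\item[(i)] $0\le\lambda\le\frac23\mu$. Hence $\nu\le2\mu$ and $\vartheta\le\frac13$. Stokes' hypothesis $\lambda=0$ is included.
\item[(ii)] $\rho_0>0$ and $f$ are smooth on $\overline\Omega$, symmetric and independent of time, and $e_0$ is a positive constant.
\item[(iii)] Let $p_0:=(\gamma-1)\rho_0e_0$. The initial acceleration $g:=(f-\nabla p_0)/\rho_0$ points into the fluid at the corner, that is, $g_1(0)>0$.
\end{enumerate}
\end{assumption}

\begin{definition}[Bounded weak solution]
A bounded weak solution on $(0,T)$ is a triple $(\rho,v,e)\in L^\infty(\Omega_T)$ with $\rho\ge0$, $v\in L^2(0,T;H^1_0)$ and $e\in L^2(0,T;H^1)$ that satisfies \eqref{NS} weakly. The test functions for \eqref{mom} vanish on $\partial\Omega$; those for \eqref{mass} and \eqref{ener} need not. No symmetry is required.
\end{definition}

We need the following form of a classical energy identity. It does not use a lower bound on the density. Throughout, $\cX$ stands for either $H^1_0(\Omega)^2$ or $H^1(\Omega)$.

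\begin{lemma}[Energy identity]\label{l:energy}
Let $\rho\ge0$ and $b$ be bounded, with $\partial_t\rho+\Div(\rho b)=0$ in $L^2(0,T;(H^1)')$ and $\rho(0)=\rho_0$. Let $z\in L^2(0,T;\cX)$ satisfy
\[
\partial_t(\rho z)+\Div(\rho z\otimes b)=F,\qquad (\rho z)(0)=0 .
\]
Assume that $F\in L^2(0,T;\cX')$, or that $z$ is bounded and $F\in L^2(0,T;\cX')+L^1(\Omega_T)$. Then for all $\psi\in C^1(\overline\Omega)$ and a.e.\ $t$,
\[
\int_\Omega\psi\rho|z|^2(t)=\int_0^t\Big(2\langle F,\psi z\rangle+\int_\Omega\rho|z|^2b\cdot\nabla\psi\Big).
\]
\end{lemma}
\begin{proof}
For negative times, extend $\rho$ by $\rho_0$ and extend $b,z,F$ by zero. Denoting the time shift by $h$ with a superscript, we have
\[
(\rho^hz^h-\rho z)\cdot(z^h+z)=\rho^h|z^h|^2-\rho|z|^2+(\rho^h-\rho)\,z\cdot z^h .
\]
Multiply by $\psi/h$ and integrate over $(-h,t)\times\Omega$. Express the difference quotients of $\rho z$ and $\rho$ through the time averages of their equations. As $h\to0$, we have $z^h\to z$ in $L^2(H^1)$, and the averages of $F$, $\rho z\otimes b$ and $\rho b$ converge strongly. The averages of $\rho b$ stay bounded. The limit is
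\[
\int_0^t\Big(2\langle F,\psi z\rangle+2\int_\Omega\rho z\cdot(b\cdot\nabla)(\psi z)\Big)
=\int_\Omega\psi\rho|z|^2(t)+\int_0^t\!\!\int_\Omega\rho b\cdot\nabla(\psi|z|^2),
\]
which is the claim.
\end{proof}

Taking $z=v$ gives the local balance of kinetic energy. For bounded weak solutions, \eqref{ener} is therefore equivalent to
\begin{equation}\label{int}
\partial_t(\rho e)+\Div(\rho ev)-k\Delta e=\st(v):\nabla v-p\Div v .
\end{equation}

\section{The corner singularity and the initial layer}\label{s:corner}
This section concerns linear problems only. We allow every $\nu\in[\mu,2\mu]$, that is, every $\vartheta\in[0,\frac13]$.

\subsection{The singular field}
At a corner of opening $\omega$, the singular exponents of $L$ with Dirichlet conditions are the nonzero roots of
\[
\sin(\omega\zeta)=\pm\vartheta\zeta\sin\omega .
\]
The plus sign corresponds to fields that are symmetric about the bisector; see \cite{Grisvard89,KMR}. We have $|\sin(\omega\zeta)/\zeta|\ge|\sin\omega|$ on the lines $\operatorname{Re}\zeta\in\{0,1\}$, and also for large $|\operatorname{Im}\zeta|$. By Rouch\'e's theorem, there is no root with $0<\operatorname{Re}\zeta\le1$ at a convex corner. At the origin there is exactly one such symmetric root, and it is simple. We call it $\sigma$. Comparing signs at $\zeta=\pi/(2\beta)$ and at $\zeta=1$ gives
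\begin{equation}\label{sigma}
\sin(2\beta\sigma)=\vartheta\sigma\sin(2\beta),\qquad \tfrac12<\tfrac{\pi}{2\beta}\le\sigma<1 .
\end{equation}
Identify $\R^2$ with $\mathbb C$ and define
\[
S:=z^\sigma-\vartheta\sigma z\bar z^{\sigma-1}+B\bar z^\sigma,\qquad
B:=\vartheta\sigma\cos(2\beta)-\cos(2\beta\sigma).
\]
Then $S=0$ on $\partial K$ by \eqref{sigma}. Moreover $LS=0$, because $Lv=2(\nu+\mu)\partial_{\bar z}(\partial_zv+\vartheta\overline{\partial_zv})$. The radial and angular components of $S$ are $r^\sigma P(\varphi)$ and $-r^\sigma Q(\varphi)$, where
\begin{align*}
P&=(1-\vartheta\sigma)\cos((1-\sigma)\varphi)+B\cos((1+\sigma)\varphi),\\
Q&=(1+\vartheta\sigma)\sin((1-\sigma)\varphi)+B\sin((1+\sigma)\varphi).
\end{align*}

\begin{lemma}[Expansion]\label{l:S}
There is $c>0$ such that, for $0\le\varphi\le\beta$,
\begin{gather}
\Div S=r^{\sigma-1}d(\varphi),\qquad d(\varphi):=2\sigma(1-\vartheta)\cos((1-\sigma)\varphi)\ge c,\label{divS}\\
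Q(\varphi)\ge c\varphi(\beta-\varphi),\qquad 0<P(0)<3(1-\vartheta).\label{PQ}
\end{gather}
\end{lemma}
\begin{proof}
By \eqref{sigma} we have $(1-\sigma)\beta<\frac\pi2$ and $\pi<(1+\sigma)\beta<2\pi$. The first inequality and the formula $\Div S=2\operatorname{Re}\partial_zS$ give \eqref{divS}. Together with $Q(\beta)=0$, the two inequalities give $B>0$. Hence
\[
0<P(0)=1-\vartheta\sigma+B\le2-\vartheta\sigma(1-\cos2\beta)<3(1-\vartheta).
\]
Next, the derivative of $Q/\sin((1-\sigma)\varphi)$ is $B\Theta/\sin^2((1-\sigma)\varphi)$, with $\Theta:=\sigma\sin2\varphi-\sin2\sigma\varphi$. The function $\Theta'=-4\sigma\sin((1+\sigma)\varphi)\sin((1-\sigma)\varphi)$ is first negative and then positive. Also $\Theta(0)=0$ and $\Theta(\beta)=\sigma(1-\vartheta)\sin2\beta<0$. Thus $\Theta<0$ on $(0,\beta]$. So $Q/\sin((1-\sigma)\varphi)$ decreases strictly to a simple zero at $\beta$, which gives the bound on $Q$.
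\end{proof}

We recall the standard theory of corner singularities \cite{Kondratiev,MP77,MP78,Grisvard89}, specialized to the above distribution of exponents. Let $\chi$ be a smooth radial cut-off function, supported in $\mathcal P$ and equal to $1$ near the origin.

\begin{proposition}[Elliptic decomposition]\label{p:ell}
There is $q_*\in(2,4]$ with the following property. Let $2\le q\le q_*$, let $h\in L^q(\Omega)^2$ be symmetric, and let $u\in H^1_0(\Omega)^2$ solve $-Lu=h$. Then
\[
u=A(u)S+w,\qquad |A(u)|+\|w\|_{W^{2,q}}\le C\|h\|_q .
\]
The number $A(u)$ is given by
\begin{equation}\label{dual}
A(u)=-\int_KL(\chi u)\cdot S^*,
\end{equation}
where $S^*$ is a suitably normalized symmetric solution of $LS^*=0$ that is homogeneous of degree $-\sigma$ and vanishes on $\partial K\setminus\{0\}$. Since the root $\sigma$ is simple, $\sigma$ and the angular profiles of $S$ and $S^*$ depend continuously on $\nu$.
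\end{proposition}

Formula \eqref{dual} is local, so it also defines $A(u)$ for fields on $K$. We fix exponents
\[
4<q_0<\frac2{1-\sigma}<q_1,\qquad \frac{q_0}{q_1}\ge\frac67 .
\]
Then $\nabla S\in L^{q_0}(\Omega)$ and $\nabla S^*\in L^{q_1'}(\Omega)$. Suppose that $-Lu=h+\nabla\Pi$ with symmetric $h\in L^2$ and $\Pi\in H^1$. An integration by parts in \eqref{dual} gives
\begin{equation}\label{Abound}
|A(u)|\le C(\|h\|_2+\|\Pi\|_{q_1}).
\end{equation}
Finally, a symmetric solution of the Neumann problem for $\Delta$ in $\Omega$ solves the Neumann problem in the convex set $\Omega_+$. By \cite[\S3.2]{Grisvard85} it satisfies
\begin{equation}\label{Neu}
\|y\|_{H^2}\le C(\|\Delta y\|_2+\|y\|_{H^1}).
\end{equation}

\subsection{The wedge problem}
For small $c_1>0$, the Lax--Milgram lemma applies to $I-L$ in $H_0^1(K)^2$ with either of the weights $\exp(\pm c_1r)$. There is thus a unique $W$ with $\exp(-c_1r)W\in H^1_0(K)^2$ and
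\[
W-LW=\bi\quad\text{in }K .
\]
It is symmetric and depends continuously on $\nu$. The sign of its singular coefficient is not obvious, because $L$ has no maximum principle.

\begin{lemma}[Sign of the coefficient]\label{l:sign}
We have $A(W)>0$.
\end{lemma}
\begin{proof}
(i) \emph{Decay.} Set $Z:=\bi-W$, so that $Z=LZ$. Let $\tau:=(\cos\beta,\sin\beta)$, and let $n$ be the inward normal to the wall $\varphi=\beta$. The field
\[
Z^+:=(\bi\cdot n)\exp(-x\cdot n/\sqrt\nu)\,n+(\bi\cdot\tau)\exp(-x\cdot n/\sqrt\mu)\,\tau
\]
solves the same equation and equals $\bi$ on this wall. Let $Z^-$ be its mirror image. Let $\chi^\pm(\varphi)$ be cut-off functions equal to $1$ near $\pm\beta$ and to $0$ for $|\varphi\mp\beta|>\frac\pi4$. The field $(1-\chi)(Z-\chi^+Z^+-\chi^-Z^-)$ vanishes on $\partial K$, and its image under $I-L$ decays exponentially. By the weighted theory and local regularity, this field decays exponentially, and so do its derivatives. The same is therefore true of $Z$ along the axis. Since $\tau\cdot\nabla Z^+=0$, it is also true in $K_+$ of
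\[
D:=\tau\cdot\nabla Z .
\]

(ii) \emph{The coefficient is not zero.} Suppose that $A(W)=0$. Then $Z\in W^{2,q_*}$ near the origin. Since $Z$ is constant on two transversal rays, $\nabla Z(0)=0$. The field $D$ is bounded, belongs to $H^1(K_+)$, solves $D=LD$, and vanishes on the wall $\varphi=\beta$. Consider the quadratic form
\[
\mathfrak q(D):=\nu\big((\partial_1D_1)^2+(\partial_2D_2)^2\big)+\mu\big((\partial_1D_2)^2+(\partial_2D_1)^2\big)+2(\nu-\mu)\,\partial_1D_2\,\partial_2D_1 .
\]
It is a Lagrangian for $L$, and it is nonnegative because $0\le\nu-\mu\le\mu$. Green's formula in $K_+$ gives
\[
\int_{K_+}\big(\mathfrak q(D)+|D|^2\big)=-\int_0^\infty\Big[\big(\mu\partial_2D_1+(\nu-\mu)\partial_1D_2\big)D_1+\nu D_2\partial_2D_2\Big]_{x_2=0}\mathrm dx_1 .
\]
The origin contributes nothing, since $D$ is bounded and $\nabla D\in L^2$. Set $X:=Z_1(\cdot,0)$ and $Y:=\partial_2Z_2(\cdot,0)$. By symmetry, we have on the axis
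\[
D_1=X'\cos\beta,\qquad D_2=Y\sin\beta,\qquad \partial_2D_2=Y'\cos\beta .
\]
The first component of $Z=LZ$ gives, on the axis,
\[
\mu\partial_2D_1+(\nu-\mu)\partial_1D_2=\big(\mu\partial_2^2Z_1+(\nu-\mu)Y'\big)\sin\beta=(X-\nu X'')\sin\beta .
\]
The boundary integrand is thus an exact derivative. As $X(0)=1$ and $X'(0)=Y(0)=0$, we obtain
\[
0\le\int_{K_+}\big(\mathfrak q(D)+|D|^2\big)=-\tfrac12\sin\beta\cos\beta\,\Big[X^2-\nu (X')^2+\nu Y^2\Big]_0^\infty=\tfrac12\sin\beta\cos\beta .
\]
This is impossible, because $\frac\pi2<\beta<\pi$.

(iii) \emph{The sign.} By \eqref{dual}, $A(W)$ is continuous in $\nu\in[\mu,2\mu]$. By (ii), it suffices to consider $\nu=\mu$. In that case $\sigma=\pi/(2\beta)$, $S=2r^\sigma\cos(\sigma\varphi)\bi$ and $W=W_1\bi$, with $0\le W_1\le1$. So $W_1$ is superharmonic and positive. Hopf's lemma on the arc $r=1$ and the maximum principle give $W_1\ge cr^\sigma\cos(\sigma\varphi)$ for $r<1$. Since $W=A(W)S+O(r)$, we conclude that $A(W)>0$.
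\end{proof}

\subsection{The initial layer}
Let $V$ solve $\rho_0\partial_tV=LV$ in $\Omega$, with $V=0$ on $\partial\Omega$ and $V(0)=g$. Set $\vl(t):=\int_0^tV$. Then
\begin{equation}\label{vlin}
-L\vl=\rho_0(g-V).
\end{equation}

\begin{lemma}[Linear flow]\label{l:layer}
For $0<t\le1$ we have
\begin{equation}\label{Vest}
\|V\|_2\le C,\qquad \|V\|_4\le Ct^{-1/8},\qquad \|V\|_{H^1}\le Ct^{-1/4},\qquad \|\partial_tV\|_2\le Ct^{-3/4}.
\end{equation}
Moreover, as $t\to0$,
\[
A(\vl(t))=(a+o(1))\,t^{1-\sigma/2},\qquad a:=\frac{A(W)}{\Gamma(2-\sigma/2)}\,\rho_0(0)^{\sigma/2}g_1(0)>0 .
\]
\end{lemma}
\begin{proof}
The field $\tilde g:=g\min(1,\operatorname{dist}(\cdot,\partial\Omega)/\sqrt t)$ lies in $H^1_0$. It satisfies $\|g-\tilde g\|_2\le Ct^{1/4}$ and $\|\tilde g\|_{H^1}\le Ct^{-1/4}$. Apply the spectral theorem for $\rho_0^{-1}L$ in $L^2(\rho_0\,\mathrm dx)$ to $\tilde g$ and to $g-\tilde g$. This gives \eqref{Vest}, the $L^4$ bound following by interpolation.

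Write $t=\rho_0(0)\varepsilon^2$. On $\Omega/\varepsilon$, set $V^\varepsilon(s,x):=V(ts,\varepsilon x)$ and $v^\varepsilon(s):=\int_0^sV^\varepsilon$. Then
\[
A(\vl(t))=\rho_0(0)^{\sigma/2}\,t^{1-\sigma/2}A(v^\varepsilon(1)),\qquad
\frac{\rho_0(\varepsilon x)}{\rho_0(0)}\partial_sV^\varepsilon=LV^\varepsilon .
\]
The data $g(\varepsilon x)$ are bounded and tend to $g(0)=g_1(0)\bi$. Test the equation with $\exp(-2c_1r)V^\varepsilon$. This gives weighted bounds in $L^\infty(L^2)\cap L^2(H^1)$ that are uniform in $\varepsilon$ and grow at most like $\exp(Cc_1^2s)$. The same estimate gives uniqueness in the weighted class on $K$. Hence $v^\varepsilon(1)\rightharpoonup g_1(0)v^\infty(1)$ locally in $H^1$, where
\[
\partial_sv^\infty-Lv^\infty=\bi\ \text{ in }K,\qquad v^\infty|_{\partial K}=0,\qquad v^\infty(0)=0 .
\]
By \eqref{vlin}, $Lv^\varepsilon(1)$ is locally bounded in $L^2$. So \eqref{dual} gives $A(v^\varepsilon(1))\to g_1(0)A(v^\infty(1))$. Uniqueness also gives $v^\infty(s,x)=sv^\infty(1,x/\sqrt s)$ and $W=\int_0^\infty\exp(-s)v^\infty(s)\,\mathrm ds$. Therefore $A(W)=\Gamma(2-\sigma/2)A(v^\infty(1))$, and Lemma~\ref{l:sign} completes the proof.
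\end{proof}

\section{Hyperbolic step}\label{s:hyp}
We now solve the mass equation for a given velocity whose singular coefficient is close to that of $\vl$.

\subsection{Trial fields}
Fix $\delta\in(\frac{1-\sigma}2,\frac14)$ and set $\eta:=\frac{1-\sigma}4<\frac18$. An exponent $q\in(2,q_*]$, depending only on $\Omega$ and $\lambda/\mu$, will be fixed in the proof of Theorem~\ref{t:density}.

For $T\le1$, let $\cK_T$ be the set of symmetric pairs $(b,\theta)\in H^1(0,T;H^1_0(\Omega)^2\times H^1(\Omega))$ such that $b(0)=0$, $\theta(0)=e_0$, $b=A(t)S+w$, and, for a.e.\ $t\in(0,T)$,
\begin{subequations}\label{trial}
\begin{gather}
\|\partial_tb\|_{L^2(0,t;H^1)}+\|\partial_t\theta\|_{L^2(0,t;H^1)}\le t^\delta,\qquad \|\partial_t\theta\|_{L^2(\Omega_t)}\le t^{1/2+\delta},\label{trialA}\\
\tfrac12at^{1-\sigma/2}\le A(t)\le2at^{1-\sigma/2},\label{trialB}\\
\|w\|_{L^2(0,T;W^{2,q})}\le1,\qquad \|w(t)\|_{H^2}\le t^{-\eta},\qquad \|\theta(t)-e_0\|_{H^2}\le1 .\label{trialC}
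\end{gather}
\end{subequations}
This set is convex. For small $T$ it contains $(\vl,e_0)$, by \eqref{vlin}, Proposition~\ref{p:ell} and Lemma~\ref{l:layer}. In \S\S\ref{s:hyp}--\ref{s:par}, the constants $c$ and $C$ depend neither on $T$ nor on the pair $(b,\theta)\in\cK_T$.

By \eqref{trialA}, $\|b\|_{H^1}+\|\theta-e_0\|_{H^1}\le t^{1/2+\delta}$. Since $\frac12+\delta>1-\frac\sigma2$, it follows that $\|w\|_{H^1}\le Ct^{1-\sigma/2}$. Note that $1-\frac\sigma2-\eta>\frac12$. Interpolating with \eqref{trialC}, we obtain
\begin{equation}\label{best}
\|b\|_\infty\le Ct^{1/2},\qquad \|b\|_{W^{1,4}}+\|\theta-e_0\|_{W^{1,4}}\le Ct^{1/4},\qquad \|b\|_{W^{1,q_0}}\le Ct^{-\eta}.
\end{equation}
We also introduce
\[
M(t):=\|w(t)\|_{W^{2,q}},\qquad R(t):=\Big(\int_0^tA\Big)^{1/(1-\sigma)} .
\]
Then $\int_0^tM\le t^{1/2}$, and $R^{1-\sigma}$ is comparable to $t^{2-\sigma/2}$.

\subsection{An adapted norm}
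The flow of $S$ shears the density gradient near the walls and may steepen it near the axis. The next lemma says that, in a suitable norm, dilution is stronger than both effects. Let $\Sigma(\varphi):=r^{1-\sigma}\nabla S$; the trace of this matrix is $d(\varphi)$.

\begin{lemma}[Adapted norm]\label{l:norm}
There are $c_0>0$ and a smooth family of symmetric positive definite matrices $G(\varphi)$, $0\le\varphi\le\beta$, such that
\begin{equation}\label{metric}
\xi\cdot G\Sigma^{\mathsf T}\xi+\tfrac12Q\,\xi\cdot G'\xi+\tfrac12d\,\xi\cdot G\xi\ge c_0\,\xi\cdot G\xi\qquad\forall\xi\in\R^2 .
\end{equation}
\end{lemma}
\begin{proof}
By symmetry, $\Sigma(0)$ is diagonal, with entries $\sigma P(0)$ and $d(0)-\sigma P(0)$. Both exceed $-\frac12d(0)$, because $\frac32d(0)-\sigma P(0)=\sigma(3(1-\vartheta)-P(0))>0$ by \eqref{PQ}. We take $G_0(0):=I$.

Since $S$ vanishes on the wall, $\Sigma(\beta)$ has rank one. Its eigenvalues are $0$ and $d(\beta)>0$. Choose $G_0(\beta)$ so that the two eigenvectors of $\Sigma(\beta)^{\mathsf T}$ are orthogonal for it. Then $\xi\cdot G_0(\beta)\Sigma(\beta)^{\mathsf T}\xi\ge0$.

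Define $G_0$ in between by linear interpolation. As $Q(0)=Q(\beta)=0$, inequality \eqref{metric} holds for $G_0$ near both endpoints. Now set $G:=\exp(2N\varphi)G_0$. This adds $NQ$ to the quotient of the left side of \eqref{metric} by $\xi\cdot G\xi$. Since $Q>0$ on $(0,\beta)$, any large $N$ works.
\end{proof}

\subsection{Density update}
The key result of this section is the following.

\begin{theorem}[Density]\label{t:density}
Let $(b,\theta)\in\cK_T$. The problem $\partial_t\rho+\Div(\rho b)=0$, $\rho(0)=\rho_0$, has a unique bounded weak solution. It is symmetric, and for $0<t<T$ it has the following properties.
\begin{enumerate}
\item[(i)] $0\le\rho(t,x)\le C\exp\big(-c(R(t)/|x|)^{1-\sigma}\big)$.
\item[(ii)] $\rho(t)\in W^{1,q}(\Omega)$ and $\|\nabla\rho(t)\|_q\le Ct^{-\eta/2}$.
\item[(iii)] The zero set of $\rho(t)$ in $\overline\Omega$ is a segment $[0,\ell(t)]\times\{0\}$, where $\ell(t)>0$ and
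\[
\ell(t)^{1-\sigma}=(1-\sigma)P(0)\,(1+O(t^{1/2}))\int_0^tA .
\]
\item[(iv)] $\|\partial_t\rho\|_2\le Ct^{3/8}$, $\|\rho-\rho_0\|_4\le Ct^{5/4}$ and $\|\rho-\rho_0\|_{q_1}\le Ct^{3/4}$.
\end{enumerate}
\end{theorem}
\begin{proof}
The difference $\hat\rho$ of two bounded solutions satisfies $\partial_t|\hat\rho|+\Div(|\hat\rho|b)=0$ by \cite{DL}. This gives uniqueness. We construct the solution in $\Omega_+$ and extend it by reflection.

(i) The field $w$ is Lipschitz with constant $CM$ and vanishes at the origin, and $w_2=0$ on the axis. Along a trajectory of $b$ in $\Omega_+$, we therefore have
\[
\dot r=Ar^\sigma P+O(Mr),\qquad \dot\varphi=-Ar^{\sigma-1}Q+O(M\varphi).
\]
We use \eqref{PQ} and the bound $|P|\le C(\beta-\varphi)$. For large $N$, they give $P+N\varphi Q\ge0$ and $P-NQ/\varphi\le0$ on $(0,\beta)$. Hence
\[
\ddt\big(\log r-\tfrac12N\varphi^2\big)\ge-CM,\qquad \ddt\big(\log r+N\log\varphi\big)\le CM .
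\]
It follows that
\begin{equation}\label{traj}
c\,r(t)\varphi(t)^N\le r(s)\le Cr(t)\qquad\text{for }0\le s\le t .
\end{equation}
So a trajectory in $\Omega_+$ stays away from the origin, both forward and backward in time. Away from the origin, $b$ is $C^1$ with a norm that is integrable in time. It vanishes on $\partial\Omega$ and is tangent to the axis. Its flow is thus a $C^1$ diffeomorphism of $\Omega_+$ onto itself, with Jacobian $J=\exp\int_0^t\Div b$. Let $\rho$ be the push-forward of $\rho_0$. It is a weak solution, and along trajectories
\begin{equation}\label{lag}
\rho(t,x(t))=\rho(s,x(s))\exp\Big(-\int_s^t\Div b\Big).
\end{equation}
By \eqref{divS}, $\Div b\ge cAr^{\sigma-1}-CM$. Together with the upper bound in \eqref{traj}, this proves (i).

(ii) We have $\Div b\in L^1(0,T;W^{1,q}_{\rm loc}(\Omega_+))$. We may therefore differentiate \eqref{lag}, with $s=0$, with respect to the starting point. Along almost every trajectory, $\xi:=\nabla\rho$ satisfies
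\[
\dot\xi=-(\nabla b)^{\mathsf T}\xi-(\Div b)\xi-\rho\nabla\Div b .
\]
Since $R'=AR^\sigma/(1-\sigma)$, we have $|\ddt\log(r+R)|\le C_0Ar^{\sigma-1}+CM$, where $C_0$ depends only on $\beta$ and $\vartheta$. We fix $\varepsilon$ and then $q$ such that
\[
0<\varepsilon<1-\sigma,\qquad \varepsilon C_0\le c_0,\qquad \varepsilon\,\frac{2-\sigma/2}{1-\sigma}\le\eta,\qquad 2<q<\min(2+\varepsilon,q_*).
\]
Set $\Xi:=(r+R)^\varepsilon(\xi\cdot G(\varphi)\xi)^{q/2}J$. In the logarithmic derivative of $(\xi\cdot G\xi)^{q/2}J$, the terms that come from $AS$ and are homogeneous in $\xi$ add up to
\[
-qAr^{\sigma-1}\Big(\frac{\xi\cdot G\Sigma^{\mathsf T}\xi+\frac12Q\,\xi\cdot G'\xi}{\xi\cdot G\xi}+\Big(1-\frac1q\Big)d\Big).
\]
By Lemma~\ref{l:norm} and $q\ge2$, this is at most $-2c_0Ar^{\sigma-1}$. Consequently,
\[
\dot\Xi\le(-c_0Ar^{\sigma-1}+CM)\,\Xi+C(r+R)^\varepsilon|\xi|^{q-1}\rho\,\big(Ar^{\sigma-2}+|\nabla^2w|\big)J .
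\]
Young's inequality bounds the term containing $Ar^{\sigma-2}$ by
\[
c_0Ar^{\sigma-1}\Xi+CAr^{\sigma-1-q}(r+R)^\varepsilon\rho^qJ .
\]
Let $\mathcal I(t)$ be the integral of $\Xi$ over a compact set of starting points in $\Omega_+$. Change variables back to $x$. Use H\"older's inequality for the term containing $\nabla^2w$, and use (i) for the other source term. Since $\sigma+1-q+\varepsilon<0$, we get
\begin{align*}
\mathcal I'&\le CM(1+\mathcal I)+CA\int_0^\infty r^{\sigma-q}(r+R)^\varepsilon\exp\big(-c(R/r)^{1-\sigma}\big)\,\mathrm dr\\
&\le CM(1+\mathcal I)+CAR^{\sigma+1-q+\varepsilon}.
\end{align*}
The last term is a constant multiple of $(R^{2+\varepsilon-q})'$, and $2+\varepsilon-q>0$. Gronwall's lemma gives $\mathcal I\le C$, uniformly in the compact set. Hence $R^\varepsilon\int_{\Omega_+}|\nabla\rho|^q\le C$. This proves (ii), by the choice of $\varepsilon$ and because even reflection preserves $W^{1,q}$.

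(iii) By (ii), $\rho(t)$ is continuous on $\overline\Omega$, and $\rho(t,0)=0$ by (i). By continuity, \eqref{lag} extends to all trajectories in $\overline{\Omega}_+$ that avoid the origin during $[s,t]$. With \eqref{traj}, this shows that $\rho(t)>0$ off the axis. On the axis, $y:=x_1^{1-\sigma}$ satisfies
\begin{equation}\label{axis}
\dot y=(1-\sigma)P(0)A+O(My).
\end{equation}
Let $\ell(t)$ be the infimum of the positions reached at time $t$ by trajectories starting at points $x_1>0$. Integrating \eqref{axis} and letting $y(0)\to0$ gives the formula for $\ell(t)$.

The points with $x_1>\ell(t)$ lie on such trajectories, so $\rho(t)>0$ there. If $0<x_1\le\ell(t)$, the backward trajectory tends to the origin at some time $s_0\ge0$. Along it, \eqref{axis} gives
\[
\Div b\ge cA/y-CM\ge c'\dot y/y-C'M .
\]
Hence $\int_s^t\Div b\to\infty$ as $s\downarrow s_0$. Since $\rho$ is bounded, \eqref{lag} gives $\rho(t,x_1,0)=0$.

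(iv) The first bound follows from $\partial_t\rho=-\rho\Div b-b\cdot\nabla\rho$, together with \eqref{best} and (ii). Next,
\[
(\partial_t+b\cdot\nabla)(\rho-\rho_0)=-\rho\Div b-b\cdot\nabla\rho_0 .
\]
As $\rho$ is bounded, the usual $L^s$ estimate gives $\|\rho-\rho_0\|_s\le C\int_0^t\|b\|_{W^{1,s}}$ for $s\in\{4,q_0\}$. By \eqref{best}, the right side is at most $Ct^{5/4}$ for $s=4$ and $Ct^{7/8}$ for $s=q_0$. Interpolation between $L^{q_0}$ and $L^\infty$ gives the last bound, because $q_0/q_1\ge\frac67$.
\end{proof}

\section{Parabolic step}\label{s:par}
Let $(b,\theta)\in\cK_T$, let $\rho$ be given by Theorem~\ref{t:density}, and set $p:=(\gamma-1)\rho\theta$. We define a new velocity $u$ and a new internal energy $e$ by solving in turn
\begin{subequations}\label{lin}
\begin{align}
\rho\partial_tu-Lu&=F_u:=f-\nabla p-\rho\,b\cdot\nabla b, & u|_{\partial\Omega}&=0, & u(0)&=0,\label{linu}\\
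\rho\partial_te-k\Delta e&=F_e:=\st(u):\nabla u-p\Div u-\rho\,b\cdot\nabla\theta, & \partial_ne|_{\partial\Omega}&=0, & e(0)&=e_0 .\label{line}
\end{align}
\end{subequations}
Theorem~\ref{t:density} and \eqref{trial}--\eqref{best} give
\begin{equation}\label{pest}
\|p\|_\infty\le C,\quad \|\nabla p\|_q\le Ct^{-\eta/2},\quad \|p-p_0\|_{q_1}\le Ct^{1/2+\delta},\quad \|\partial_tp\|_{L^2(\Omega_t)}\le Ct^{1/2+\delta}.
\end{equation}

\subsection{A degenerate parabolic problem}
As is customary in the presence of vacuum \cite{ChoKim}, we estimate the time derivatives of the unknowns. Let $\mathcal L$ denote $L$ if $\cX=H^1_0(\Omega)^2$, and $k\Delta$ with the Neumann condition if $\cX=H^1(\Omega)$. In both cases $L^{4/3}\subset\cX'$.

\begin{lemma}[Degenerate problem]\label{l:deg}
Let $F\in L^2(0,T;\cX')$. There is a unique $z\in L^2(0,T;\cX)$ with $\partial_t(\rho z)-\mathcal Lz=F$ and $(\rho z)(0)=0$. For a.e.\ $t$,
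\[
\|\sqrt\rho\,z(t)\|_2+\|z\|_{L^2(0,t;H^1)}\le C\|F\|_{L^2(0,t;\cX')}.
\]
\end{lemma}
\begin{proof}
Since $\rho$ is bounded and $\int_\Omega\rho=\int_\Omega\rho_0$, Poincar\'e's inequality gives
\begin{equation}\label{poin}
\|z\|_{H^1}\le C(\|\nabla z\|_2+\|\sqrt\rho\,z\|_2).
\end{equation}
By Lemma~\ref{l:energy}, every solution satisfies
\[
\tfrac12\ddt\|\sqrt\rho\,z\|_2^2-\langle\mathcal Lz,z\rangle=\langle F,z\rangle-\int_\Omega\rho z\cdot(b\cdot\nabla z).
\]
The last term is at most $C\|\sqrt\rho\,z\|_2\|\nabla z\|_2$ in absolute value. Gronwall's lemma gives the estimate, and hence uniqueness. For existence, replace $\rho$ by $\rho+\epsilon$ in the term $\partial_t(\rho z)$ and use Galerkin's method. The same estimate holds uniformly in $\epsilon$, and we pass to the weak limit.
\end{proof}

Differentiating \eqref{lin} in time and applying the lemma shows that each problem in \eqref{lin} has at most one solution in $H^1(0,T;\cX)$. In particular, such solutions are symmetric.

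\subsection{Velocity update}
\begin{lemma}[Velocity]\label{l:vel}
Problem \eqref{linu} has a solution $u=A(u)S+w_u$ that satisfies
\begin{gather*}
\|\partial_tu\|_{L^2(0,t;H^1)}\le Ct^{1/4},\qquad |A(u)-A(\vl)|\le Ct^{1/2+\delta},\\
\|w_u(t)\|_{H^2}\le Ct^{-\eta/2},\qquad \|w_u\|_{L^2(0,T;W^{2,q})}\le CT^{1/4}.
\end{gather*}
\end{lemma}
\begin{proof}
Set $F:=\partial_tF_u-\partial_t((\rho-\rho_0)V)$. By \eqref{Vest}, \eqref{best} and Theorem~\ref{t:density}(iv),
\begin{align*}
\|\partial_t(\rho\,b\cdot\nabla b)\|_{4/3}
&\le C\big(\|\partial_t\rho\|_2\|b\|_\infty\|\nabla b\|_4+\|\partial_tb\|_4\|\nabla b\|_2+\|b\|_\infty\|\nabla\partial_tb\|_2\big)\\
&\le Ct+Ct^{1/2}\|\partial_tb\|_{H^1},\\
\|\partial_t((\rho-\rho_0)V)\|_{4/3}
&\le\|\partial_t\rho\|_2\|V\|_4+\|\rho-\rho_0\|_4\|\partial_tV\|_2\le Ct^{1/4}.
\end{align*}
Together with \eqref{trialA} and \eqref{pest}, this gives $\|F\|_{L^2(0,t;H^{-1})}\le Ct^{1/2+\delta}$. Let $z$ be the corresponding solution in Lemma~\ref{l:deg}. Then
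\begin{equation}\label{zest}
\|\sqrt\rho\,z(t)\|_2+\|z\|_{L^2(0,t;H^1)}\le Ct^{1/2+\delta}.
\end{equation}
The field $V+z$ solves $\partial_t(\rho(V+z))-L(V+z)=\partial_tF_u$, with initial momentum $\rho_0g=F_u(0)$. Integrating in time, we see that $u:=\vl+\int_0^tz$ solves \eqref{linu}.

By \eqref{Vest} and \eqref{zest}, we obtain the first bound and also $\|\sqrt\rho\,\partial_tu\|_2\le C$. Next, by \eqref{vlin},
\[
-L(u-\vl)=-\rho z-(\rho-\rho_0)V-\rho\,b\cdot\nabla b-\nabla(p-p_0).
\]
The first three terms on the right are $O(t^{1/2+\delta})$ in $L^2$. The bound on $A(u)$ thus follows from \eqref{Abound} and \eqref{pest}. Finally,
\[
\|Lu\|_2\le Ct^{-\eta/2},\qquad \|Lu\|_q\le C(t^{-\eta/2}+\|\partial_tu\|_{H^1}),
\]
and Proposition~\ref{p:ell} gives the bounds on $w_u$.
\end{proof}

Recall that $\delta<\frac14$ and $\frac12+\delta>1-\frac\sigma2$. Lemmas~\ref{l:layer} and~\ref{l:vel} therefore give
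\begin{equation}\label{Aasym}
A(u(t))=(a+o(1))\,t^{1-\sigma/2}\quad\text{as }t\to0,\text{ uniformly over }\cK_T,
\end{equation}
and $(u,e_0)\in\cK_T$ for small $T$. In particular, $u$ satisfies the bounds stated for $b$ in \eqref{best}.

\subsection{Internal energy update}
\begin{lemma}[Internal energy]\label{l:ie}
For small $T$, problem \eqref{line} has a solution that satisfies
\[
\|\partial_te\|_{L^2(0,t;H^1)}+\|e(t)-e_0\|_{H^2}\le Ct^{1/4},\qquad \|\partial_te\|_{L^2(\Omega_t)}\le Ct^{3/4}.
\]
\end{lemma}
\begin{proof}
We have $\|F_e\|_2\le Ct^{1/2}$, so $F_e(0)=0$. Moreover,
\begin{align*}
\|\partial_tF_e\|_{4/3}\le C\big(&(1+\|\nabla u\|_4)\|\nabla\partial_tu\|_2+\|\partial_tp\|_2\|\nabla u\|_4+\|\partial_t\rho\|_2\|b\|_\infty\|\nabla\theta\|_4\\
&+\|\partial_tb\|_4\|\nabla\theta\|_2+\|b\|_\infty\|\nabla\partial_t\theta\|_2\big).
\end{align*}
The norm of the right side in $L^2(0,t)$ is at most $Ct^{1/4}$. Let $z$ be given by Lemma~\ref{l:deg} with $F=\partial_tF_e$. Then $e:=e_0+\int_0^tz$ solves \eqref{line}, and
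\[
\|\sqrt\rho\,\partial_te(t)\|_2+\|\partial_te\|_{L^2(0,t;H^1)}\le Ct^{1/4}.
\]
The $H^2$ bound follows from \eqref{line} and \eqref{Neu}. Since $\rho_0$ is bounded below,
\[
\|\partial_te\|_2^2\le C\|\sqrt\rho\,\partial_te\|_2^2+C\|\rho-\rho_0\|_2\|\partial_te\|_4^2\le Ct^{1/2}+Ct^{5/4}\|\partial_te\|_{H^1}^2 .
\]
Integration in time gives the last bound.
\end{proof}

Each bound in Lemmas~\ref{l:vel} and~\ref{l:ie} improves the corresponding bound in \eqref{trialA} or \eqref{trialC} by a positive power of time. Together with \eqref{Aasym}, this proves the main result of the section.

\begin{theorem}[Invariance of the trial set]\label{t:par}
For small $T$, the map $\Phi:(b,\theta)\mapsto(u,e)$ sends $\cK_T$ into itself.
\end{theorem}

\section{Complete solution}\label{s:complete}
We can now state and prove the main result. Let $\sigma$ be the root in \eqref{sigma}, and set
\[
c_*:=\frac{(1-\sigma)P(0)A(W)}{\Gamma(3-\sigma/2)} .
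\]
This positive number depends only on $\beta$, $\mu$ and $\lambda$.

\begin{theorem}[Vacuum formation]\label{t:main}
Let Assumption~\ref{a:data} hold. There is $T>0$ such that the following is true.
\begin{enumerate}
\item[(i)] Problem \eqref{NS} has a bounded weak solution $(\rho,v,e)$ on $(0,T)$. It satisfies $e\ge\frac12e_0$, and $\rho(t)$ is H\"older continuous on $\overline\Omega$ for each $t$.
\item[(ii)] Every bounded weak solution on an interval $(0,T')$ with $T'\le T$ coincides with it.
\item[(iii)] For every $t\in(0,T)$,
\[
\{x\in\overline\Omega:\ \rho(t,x)=0\}=[0,\ell(t)]\times\{0\},\qquad \ell(t)>0,
\]
and, as $t\to0$,
\[
\ell(t)=(1+o(1))\Big(c_*\,g_1(0)\,\rho_0(0)^{\sigma/2}\,t^{2-\sigma/2}\Big)^{1/(1-\sigma)} .
\]
\item[(iv)] There are $c,C>0$ such that $\rho(t,x)\le C\exp\big(-c\,t^{2-\sigma/2}|x|^{\sigma-1}\big)$ in $\Omega_T$.
\end{enumerate}
\end{theorem}

\begin{proof}
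\emph{Existence.} The set $\cK_T$ is bounded in $H^1(\Omega_T)$, and the constraints \eqref{trial} pass to weak limits. So $\cK_T$ is a nonempty compact convex subset of $L^2(\Omega_T)$. The space $\R S+H^2$ embeds compactly in $H^1$. By the Aubin--Lions lemma, convergence in $\cK_T$ therefore implies convergence in $L^2(0,T;H^1)$.

Let $(b_n,\theta_n)\to(b,\theta)$ in $\cK_T$. By Theorem~\ref{t:density}, the densities $\rho_n$ are bounded in $L^\infty(\Omega_T)\cap H^1(\Omega_T)$. They converge strongly to the density associated with $b$, since that density is unique. A subsequence of $(u_n,e_n)$ converges in $L^2(0,T;H^1)$, and the time derivatives converge weakly. The limit solves \eqref{lin}, so by uniqueness it equals $\Phi(b,\theta)$. Hence $\Phi$ is continuous, and Schauder's theorem provides a fixed point $(v,e)$.

With the associated density, this fixed point solves \eqref{mass}, \eqref{mom} and \eqref{int}. It is thus a bounded weak solution. By \eqref{best}, $e\ge\frac12e_0$ if $T$ is small. The rest of (i), as well as (iii) and (iv), follows from Theorem~\ref{t:density} and \eqref{Aasym}.

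\emph{Uniqueness.} We use an $L^2$ comparison in the spirit of \cite{Germain}. Let $(\rho',v',e')$ be any bounded weak solution, and write $\hat\rho:=\rho'-\rho$, $\hat v:=v'-v$, $\hat e:=e'-e$ and $\hat p:=p'-p$. The constants may now depend on the bounds for this solution. Let a dot denote $\partial_t+v\cdot\nabla$. Since $(v,e)\in H^1(0,T;H^1)$, we may use $v$ and $e$ as multipliers in the equation for $\rho'$. Subtracting the two systems gives
\begin{align*}
\partial_t\hat\rho+\Div(\hat\rho v')&=-\rho\Div\hat v-\hat v\cdot\nabla\rho,\\
\partial_t(\rho'\hat v)+\Div(\rho'\hat v\otimes v')-L\hat v&=-\nabla\hat p-\hat\rho\,\dot v-\rho'\hat v\cdot\nabla v,\\
\partial_t(\rho'\hat e)+\Div(\rho'\hat ev')-k\Delta\hat e&=(\st(\hat v)+2\st(v)):\nabla\hat v-p'\Div\hat v\\
&\qquad-\hat p\Div v-\hat\rho\,\dot e-\rho'\hat v\cdot\nabla e,
\end{align*}
with zero initial data. Set
\[
\cE:=\|\hat\rho\|_2^2+\|\sqrt{\rho'}\hat v\|_2^2+\|\sqrt{\rho'}\hat e\|_2^2,\qquad
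\Lambda:=1+M+\|\nabla\rho\|_q^2+\|\dot v\|_4^2+\|\dot e\|_4^2 .
\]
By \eqref{trial}, \eqref{best} and Theorem~\ref{t:density}(ii), $\Lambda\in L^1(0,T)$, and $\nabla v$ and $\nabla e$ are bounded in $L^4$. Since $\hat p=(\gamma-1)(\rho'\hat e+\hat\rho e)$, we have $\|\hat p\|_2^2\le C\cE$.

We renormalize the first equation \cite{DL} and obtain
\[
\ddt\|\hat\rho\|_2^2=-\int_\Omega\hat\rho^2\Div v-\int_\Omega\hat\rho^2\Div\hat v-2\int_\Omega\hat\rho\,(\rho\Div\hat v+\hat v\cdot\nabla\rho).
\]
The unbounded part of $\Div v$ has the favorable sign: by \eqref{divS}, $\Div v\ge-CM$. Moreover, $\hat\rho$ is bounded, and $\|\hat v\cdot\nabla\rho\|_2\le C\|\nabla\hat v\|_2\|\nabla\rho\|_q$ because $q>2$. Hence
\begin{equation}\label{u1}
\ddt\|\hat\rho\|_2^2\le\|\nabla\hat v\|_2^2+C\Lambda\cE .
\end{equation}
We apply Lemma~\ref{l:energy} to the second equation. The pairing of its right side with $\hat v$ is at most $C(\Lambda\cE)^{1/2}\|\nabla\hat v\|_2$. Therefore
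\begin{equation}\label{u2}
\ddt\|\sqrt{\rho'}\hat v\|_2^2+\mu\|\nabla\hat v\|_2^2\le C\Lambda\cE .
\end{equation}
The lemma also applies to the third equation, because $\hat e$ is bounded. The pairing of its right side with $\hat e$ is at most
\[
C\|\hat e\|_\infty\|\nabla\hat v\|_2^2+C\big(\|\nabla\hat v\|_2+(\Lambda\cE)^{1/2}\big)\|\hat e\|_4 .
\]
Using \eqref{poin} with $\rho'$ in place of $\rho$, we absorb $\|\nabla\hat e\|_2$ and get
\begin{equation}\label{u3}
\ddt\|\sqrt{\rho'}\hat e\|_2^2\le C_1\|\nabla\hat v\|_2^2+C\Lambda\cE .
\end{equation}
Add \eqref{u1}, \eqref{u3} and $(1+C_1)/\mu$ times \eqref{u2}. Gronwall's lemma gives $\cE=0$. Then $\hat v=0$ by \eqref{u2}, and $\hat e=0$ because $\rho>0$ almost everywhere.
\end{proof}

\begin{remark}[Three dimensions]
In the prism $\Omega\times(\R/\mathbb Z)$, the same fields, with $v_3=0$, solve the three-dimensional problem. The density then vanishes on a strip attached to the re-entrant edge. The uniqueness proof remains valid. Indeed, $H^1\subset L^4$ still holds, and the bound on $\|\hat v\cdot\nabla\rho\|_2$ can be applied on each slice $x_3=\text{const}$.
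\end{remark}

\begin{remark}[Isentropic flow]
Theorem~\ref{t:main} also holds for \eqref{mass}--\eqref{mom} with $p=\rho^\gamma$, $\gamma\ge1$, and $p_0=\rho_0^\gamma$. It suffices to delete $\theta$, $e$ and the energy equation from the proofs. The only properties of the pressure that were used are \eqref{pest} and the bound $\|\hat p\|_2^2\le C\cE$. Both hold because $\rho\mapsto\rho^\gamma$ is Lipschitz on bounded sets.
\end{remark}

\section{Illustration}\label{s:illus}
We give a concrete example and draw two consequences for approximation methods.

\subsection{The L-shaped domain}
Take $\beta=\frac{3\pi}4$ and $\mathcal P=\{|x_1|+|x_2|<\sqrt2\}$, so that $\Omega$ is the standard L-shaped domain. Let $\lambda=0$. For any $\epsilon\in(0,\frac12)$, Assumption~\ref{a:data} holds for each of the following choices:
\[
\rho_0=1-\epsilon x_1,\quad e_0=1,\quad f=0;\qquad\text{or}\qquad \rho_0=1,\quad e_0=1,\quad f=\epsilon\bi .
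\]
The first flow is unforced, and its data are analytic and as close to equilibrium as we wish. The second starts from a constant state. Here \eqref{sigma} reads $\sin(\frac{3\pi}2\sigma)=-\frac\sigma7$, so $\sigma\approx0.6875$. In both cases, the length of the vacuum segment grows like $t^{\alpha}$, with $\alpha=\frac{2-\sigma/2}{1-\sigma}\approx5.30$.

As in any impulsive start, the initial acceleration does not vanish on the walls. This alone does not cause vacuum: in a smooth domain, data of this kind produce strong solutions with positive density \cite{VZ,ChoKim}.

\subsection{Consequences for approximation methods}
\begin{corollary}[No uniform positivity]
Let Assumption~\ref{a:data} hold and let $0<t<T$. If nonnegative approximate densities $\rho_h(t)$ converge weakly in $L^1(\Omega)$ to the density $\rho(t)$ of a bounded weak solution, then $\operatorname{ess\,inf}\rho_h(t)\to0$.
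\end{corollary}
\begin{proof}
For every $\epsilon>0$, $\limsup_h\operatorname{ess\,inf}\rho_h(t)$ is at most the mean value of $\rho(t)$ over $\Omega\cap\{|x|<\epsilon\}$. By Theorem~\ref{t:main}(ii) and (iv), this mean value tends to zero with $\epsilon$.
\end{proof}

This does not contradict the discrete invariance theorem of \cite{GMPT}, which concerns a fixed mesh. It shows that, in the setting of that paper, no convergent method can have a positive lower bound on the density that is independent of the mesh.

The second consequence concerns stiffness. By Theorem~\ref{t:main}(iv), the exact kinematic viscosity $\mu/\rho$ in a cell of size $h$ at the corner is at least $c\exp(c\,t^{2-\sigma/2}h^{\sigma-1})$. It thus exceeds every power of $1/h$ as $h\to0$. This supports treating the viscous terms implicitly, as is done in \cite{GMPT}.

\section{Conclusions and Outlook}\label{s:concl}
We have shown that smooth positive data can produce vacuum for the full compressible Navier--Stokes equations with constant coefficients. This happens at a re-entrant corner of any angle, for every $\gamma>1$ and every positive conductivity. The solution is unique among bounded weak solutions, so no such solution avoids the vacuum. The vacuum set has positive length but zero area. Thus $\rho>0$ almost everywhere, although no negative power of $\rho$ is integrable.

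The corner is essential to the argument, and we do not decide whether smooth data can form vacuum in a smooth domain. The restriction $\lambda\le\frac23\mu$ enters through Lemmas~\ref{l:sign} and~\ref{l:norm}, and we do not know whether it is necessary. Without symmetry of the data, a second corner singularity appears. Its divergence changes sign, and our method does not apply. It is also open whether uniqueness extends from bounded solutions to all solutions of finite energy.

\end{document}
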